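# The Widest Threshold Window of a Sparse Graph Property

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to a constant factor, how wide the threshold window of a monotone graph property can be when its threshold lies near a rational power $n^{-\alpha}$, $0<\alpha\le1$. The result covers every threshold of the form $n^{-\alpha}(\log n)^\beta$ with $\beta\neq0$. Friedgut's theorem shows that such windows have vanishing relative width, and we find the optimal rate. It differs on the two sides of $n^{-\alpha}$ and depends on both the numerator and the denominator of $\alpha$. For example, among properties with threshold of order $(\log n)/n$, the largest relative width has order $(\log n\log\log n)^{-1/2}$.

## 1. Introduction

The study of random graphs, since Erdős and Rényi (1960), has been organized around thresholds. Let $A$ be a monotone graph property, that is, a nontrivial family of graphs on $n$ vertices that is closed under relabeling vertices and adding edges. The probability $\mu_q(A)$ that $G(n,q)$ belongs to $A$ increases from 0 to 1 with $q$. Writing $p_t$ for the solution of $\mu_q(A)=t$, we call $p_{1/2}$ the threshold of $A$ and

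$$w(A)=\log(p_{3/4}/p_{1/4})$$

the relative width of its window. Bollobás and Thomason (1987) showed that $w(A)$ is bounded, so it has the same order as $(p_{3/4}-p_{1/4})/p_{1/2}$.

Friedgut and Kalai (1996) asked how narrow the window must be as a consequence of symmetry alone. For thresholds bounded away from 0 and 1, the widest window is now known to have order $(\log n)^{-2}$ (OpenAI, 2026). Most familiar properties, however, have polynomially small thresholds, where this bound says nothing. Here Friedgut (1999) proved that $w(A)\to0$ unless the threshold is within a constant factor of a rational power of $n$. His theorem does not identify the rate.

The difficulty is that the answer depends on small subgraphs. Slightly above a rational power, the random graph contains a slowly growing number of copies of certain graphs. Each copy has a slowly growing number of extensions, which have extensions of their own. A property may depend on this hierarchy in an arbitrary way.

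In this paper we find the order of the widest window near every rational exponent in $(0,1]$. By the Margulis–Russo formula, the slope of $\mu_q(A)$ is the sum of the effects of the individual edges. We prove a sharp lower bound on this sum for all graph properties, monotone or not, and we give monotone properties that attain the resulting width.

## 2. Threshold Windows at a Given Location

All limits are taken as $n\to\infty$. We write $x\asymp y$ when $x/y$ stays bounded away from 0 and $\infty$.

**Assumption 1.** The exponent $\alpha=a/b\in(0,1]$ is a fixed fraction in lowest terms, and $p=\omega n^{-\alpha}$. Here $|\log\omega|=O(\sqrt{\log n})$, and either $\omega\to0$ or $\omega\to\infty$.

**Definition 1.** Under Assumption 1, let $K=\min(K_0,K_\infty)$, where

$$
K_\infty=\frac{\log n}{|\log\omega|+\log\log n},\qquad
K_0=\begin{cases}
\omega^{-1/(1-\alpha)} & \text{if }\omega\to0,\\[2pt]
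\omega^{b/2} & \text{if }\omega\to\infty\text{ and }b\le\binom a2,\\[2pt]
(\omega^{b}\log\omega)^{1/2} & \text{if }\omega\to\infty\text{ and }b>\binom a2.
\end{cases}
$$

In the first case we set $K_0=\infty$ when $\alpha=1$.

**Theorem 1.** *Under Assumption 1:*

*(i) every sequence of monotone graph properties with $p_{1/2}\asymp p$ has $w=O(1/K)$;*

*(ii) some sequence of monotone graph properties with $p_{1/2}\asymp p$ has $w\asymp1/K$.*

In particular, at $p=n^{-\alpha}(\log n)^\beta$ the widest window is $(\log n)^{-\gamma+o(1)}$, where

$$
\gamma=\min\Big(1,\frac{b\beta}{2}\Big)\quad(\beta>0),\qquad
\gamma=\min\Big(1,\frac{|\beta|}{1-\alpha}\Big)\quad(\beta<0).
$$

The thresholds for connectivity, diameter two and a triangle factor have orders $n^{-1}\log n$, $n^{-1/2}(\log n)^{1/2}$ and $n^{-2/3}(\log n)^{1/3}$. At each of these three locations the widest window has order $(\log n\log\log n)^{-1/2}$.

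Part (i) follows from an isoperimetric statement that does not involve monotonicity.

**Definition 2.** Let $f$ be the indicator of a graph property and let $G\sim G(n,p)$. The total influence of $f$ is

$$I_p(f)=E\sum_{e\in G}|f(G)-f(G-e)|.$$

For a monotone property, the formula of Margulis (1974) and Russo (1981) reads

$$\frac{d\mu_q(A)}{d\log q}=I_q(f).\tag{1}$$

**Theorem 2.** *Under Assumption 1 there is $c=c(\alpha)>0$ such that, for all large $n$, every graph property with $1/4\le\mu_p\le3/4$ satisfies $I_p(f)\ge cK$.*

**Remark 1.** Assumption 1 omits the case $\omega\asymp1$, in which containing a suitable fixed graph already gives $w\asymp1$. Badly approximable irrational exponents are treated in Appendix A.

## 3. Earlier Bounds and Related Work

One line of work uses symmetry together with the method of Kahn, Kalai and Linial (1988). The results of Talagrand (1994) and Friedgut and Kalai (1996) give $w=O\{\log(1/p)/\log n\}$, which is only a constant bound under Assumption 1. The improvements of Bourgain and Kalai (1997), Kelman et al. (2020) and OpenAI (2026) address much denser graphs.

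A second line describes functions of small influence when $p$ is small. It includes Friedgut (1999), Bourgain's appendix to that paper, and Hatami (2012). Keevash et al. (2019) used global hypercontractivity to obtain the sharp form of Bourgain's theorem. Filmus and Minzer (2026), following Liu and Meng's proof of Friedgut's conjecture, show that a function of influence $I$ is $\varepsilon$-close to a decision list of width $2^{O(I/\varepsilon)}$. These results do not determine the extremal width at a given location. Perkins (2024) notes the lack of a general principle for window widths beyond the distinction between sharp and coarse thresholds.

Our proof borrows from several sources. Sorting Fourier coefficients by expected subgraph counts is Friedgut's idea, and we make it quantitative with the inequality of Keevash et al. The function $v-\alpha m$ of a graph with $v$ vertices and $m$ edges, and the associated calculus of extensions, come from Shelah and Spencer (1988).

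These tools leave the coefficients indexed by graphs with $v=\alpha m$. We control those with an $L^1$ isoperimetric inequality for the hierarchy of extensions, proved through the Stein–Chen equation. Applying it at a separate noise level for each subgraph size produces the factor $\sqrt{\log\omega}$. This factor parallels the one for geometric influences in Keller, Mossel and Sen (2012).

## 4. Extremal Properties

The following examples prove part (ii) of Theorem 1. The claims made about them are derived in Appendix B.

**Example 1.** Consider the property of containing some member of a list of graphs, each with $v$ vertices and $m$ edges. Its width is at least $1/(2m)$. Suppose that $m\to\infty$, $m=O(\log n)$, and that $\xi=v/m\le1$ is bounded away from 0. The list can then be chosen so that $p_{1/2}\asymp p$, provided that

$$n^{-\xi}m^{\xi-1}=O(p)\qquad\text{and}\qquad p=O(n^{-\xi}).\tag{2}$$

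Long lists with $\xi=\alpha$ attain width $1/K_0$ below the rational power. Taking $\xi=\alpha\pm1/(bm)$ attains width $1/K_\infty$. The exception is $\alpha=1$ with $\omega\to0$, where a single star attains $1/K_\infty$.

**Example 2.** Suppose that $\omega\to\infty$, $b\le\binom a2$ and $K_0\le K_\infty$. There is a strictly balanced graph with $a$ vertices and $b$ edges, and its number of copies is approximately Poisson with mean of order $\omega^b$. Requiring at least the mean number of copies gives width of order $\omega^{-b/2}$.

**Example 3.** Suppose that $\omega\to\infty$, $b>\binom a2$ and $K_0\le K_\infty$. No graph has $a$ vertices and $b$ edges, but a larger graph $R$ can be extended by $a$ vertices and $b$ edges. Requiring that some copy of $R$ have at least $t$ such extensions gives, for suitable $t$, width of order $(\omega^b\log\omega)^{-1/2}$. At $p=(\log n)/n$, this is the property that at least $t$ edges leave some triangle.

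## 5. Discussion

Theorem 1 turns the order of magnitude of a threshold into a bound on its window, and no better bound can be drawn from that information. The bound therefore applies whenever a threshold satisfying Assumption 1 has been located up to a constant factor, whatever method was used to locate it.

The two sides of a rational power behave differently because the available subgraphs differ. Below it, a wide window requires a list of graphs long enough to compensate for the rarity of each. Above it, the relevant graphs are plentiful, and the width is set by the fluctuations of the smallest extension count.

Some ranges remain outside our results. We have not treated $\alpha>1$, thresholds of size $n^{-o(1)}$, or general irrational exponents. When $|\log\omega|$ is much larger than $\sqrt{\log n}$, the fractions $\alpha\pm1/(bm)$ in Example 1 are too far apart to reach every location, and we expect finer arithmetic to enter.

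## Appendix A. Irrational Exponents

When $\alpha$ is irrational, no nonempty graph has $v=\alpha m$, and only the simpler parts of the argument are needed. Recall that $\alpha$ is badly approximable if there is $c_\alpha>0$ with $|v-\alpha m|\ge c_\alpha/m$ for all integers $v$ and $m\ge1$. Every quadratic irrational has this property.

**Theorem 3.** *Let $\alpha\in(0,1)$ be badly approximable, let $\beta\in\mathbb R$, and let $p=n^{-\alpha}(\log n)^\beta$. Both conclusions of Theorem 1 hold with $K=(\log n/\log\log n)^{1/2}$.*

## Appendix B. Proofs

We identify a graph $T\subseteq K_n$ with its edge set. Its set of non-isolated vertices is $V(T)$, and

$$v(T)=|V(T)|,\qquad d(T)=v(T)-\alpha|T|.$$

Under Assumption 1, $d(T)$ is a multiple of $1/b$. Throughout, $n$ is large, and $c,C$ denote positive constants that may change from line to line.

Let $\sigma^2=p(1-p)$ and $\chi_T=\prod_{e\in T}(1\{e\in G\}-p)/\sigma$. These functions form an orthonormal basis. We write $\hat f(T)=E(f\chi_T)$ and $W(\mathcal T)=\sum_{T\in\mathcal T}\hat f(T)^2$. The derivative $D_ef=f(G+e)-f(G-e)$ equals $\sigma^{-1}\sum_{T\ni e}\hat f(T)\chi_{T-e}$. Hence, with $I=I_p(f)$,

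$$\operatorname{var}f\le\sum_T|T|\hat f(T)^2=\sigma^2\sum_eE|D_ef|\le I.\tag{3}$$

### B.1. Proof of Theorem 1

By (1) and (3), $w\le8/3$, so every point of $[p_{1/4},p_{3/4}]$ has order $p$. By (1) and the mean value theorem, some $q$ in this interval has $I_q(f)=1/(2w)$. The sequence $q$ satisfies Assumption 1, and replacing $p$ by $q$ changes $K$ by a bounded factor. Theorem 2 now gives (i). Part (ii) follows from (i) and the lower bounds on $w$ in Sections B.4–B.6. ∎

### B.2. Proof of Theorem 2

In this section the constants $c,C$ depend only on $\alpha$.

#### Step 1: Rare and common subgraphs

Let $\operatorname{ex}(S)$ be the expected number of copies of $S$ in $G(n,p)$. Then

$$\operatorname{ex}(S)\ge\binom n{v(S)}p^{|S|}\ge(2|S|)^{-2|S|}\,\omega^{|S|}\,n^{d(S)}.\tag{4}$$

For real $0<k\le m\le n$, choosing first the vertices and then the edges gives

$$\#\{S:|S|=m,\ v(S)\le k\}\le(3n/k)^k(2m)^m\le4n^k(2m)^m.\tag{5}$$

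**Lemma 1.** *For any family $\mathcal S$, the graphs containing a member of $\mathcal S$ have total weight $W$ at most $\sum_{S\in\mathcal S}(4p)^{|S|}$.*

*Proof.* The iterated derivative $D_Sf$ is bounded by $2^{|S|}$, and $\sum_{T\supseteq S}\hat f(T)^2=\sigma^{2|S|}E(D_Sf)^2$. ∎

**Lemma 2.** *Let $p\le1/2$ and let $\mathcal T$ be a family of graphs with at most $k$ edges. Suppose each $T\in\mathcal T$ has an edge $e_T$ such that $\operatorname{ex}(S)\ge\Lambda$ whenever $e_T\in S\subseteq T$. Then $W(\mathcal T)\le4^kI^{3/4}\Lambda^{-1/4}$.*

*Proof.* We use the following form of the inequality of Keevash et al. (2019). If $g$ has degree at most $k$, then

$$Eg^4\le16^k\sum_S\sigma^{-2|S|}\Big(\sum_{T\supseteq S}\hat g(T)^2\Big)^2.\tag{6}$$

To verify it, note that $|E\chi_e^3|\le\sigma^{-1}$ and $E\chi_e^4\le\sigma^{-2}$. For a uniform random sign $\varepsilon$, it follows that

$$E(x+y\chi_e/2)^4\le x^4+2x^2y^2+\sigma^{-2}y^4\le E(x+y\varepsilon/\sqrt3)^4+\sigma^{-2}y^4.$$

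Apply this in each coordinate, and then use the Bonami–Beckner inequality $E(\sum_Tc_T3^{-|T|/2}\varepsilon_T)^4\le(\sum_Tc_T^2)^2$. This gives (6).

Now put $g_e=\sum_{T\in\mathcal T:\,e_T=e}\hat f(T)\chi_{T-e}$. Since $|D_ef|\in\{0,1\}$, Hölder's inequality and (3) give

$$W(\mathcal T)=\sigma\sum_eE(g_eD_ef)\le I^{3/4}\Big(\sigma^{-2}\sum_eEg_e^4\Big)^{1/4}.$$

Let $J(S)=\sum_{T\supseteq S,\,|T|\le k}\hat f(T)^2$. This quantity is invariant under relabeling, and $\sum_SJ(S)\le2^k$. Thus $J(S)$ is at most $2^k$ divided by the number of copies of $S$ in $K_n$. Since $\sigma^2\ge p/2$, we get $\sigma^{-2|S|}J(S)\le4^k/\operatorname{ex}(S)$. By (6),

$$\sigma^{-2}\sum_eEg_e^4\le16^k\sum_{S:\,\operatorname{ex}(S)\ge\Lambda}|S|\,\sigma^{-2|S|}J(S)^2\le256^k/\Lambda.\qquad∎$$

Fix a small constant $\delta>0$. We will work with an integer $L\to\infty$ satisfying $L\le\delta K_\infty$. Call a quantity *moderate* if it is at most $n^{C\delta}$, and *negligible* if it is at most $n^{C\delta-c}$, where $c,C$ do not depend on $\delta$.

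Any quantity of size $\{L\max(\omega,1/\omega)\}^{O(L)}$ is moderate. A moderate multiple of a negligible quantity is negligible, and so is a fixed positive power of one. We take $\delta$ small enough that all negligible quantities below tend to zero. By (4), there is $\Lambda_0$, with $1/\Lambda_0$ negligible, such that

$$\operatorname{ex}(S)\ge\Lambda_0\quad\text{whenever }|S|\le L\text{ and }d(S)>0.\tag{7}$$

#### Step 2: The case $\omega\to0$

Let $L=\lfloor\delta K\rfloor$ and suppose that $I\le L/16$. By (3), graphs with more than $L$ edges have weight at most $1/16$.

Among the remaining graphs, consider those containing a nonempty $S$ with $d(S)\le0$. By Lemma 1 and the first bound in (5), their weight is at most

$$\sum_{m=1}^L(C\omega m^{1-\alpha})^m\le1/16.$$

Here we used that $\omega m^{1-\alpha}$ is at most $\delta^{1-\alpha}$ if $\alpha<1$, and tends to zero if $\alpha=1$.

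All other nonempty graphs have negligible total weight, by Lemma 2 and (7). This contradicts $\operatorname{var}f\ge3/16$. Hence $I>L/16$, as required.

#### Step 3: Critical graphs

From now on $\omega\to\infty$. Put

$$\lambda=\omega^b,\qquad L=\lfloor\min(\lambda^{3/5},\delta K_\infty)\rfloor.$$

Since $L\ge cK$, we may assume that $I\le L/16$. It remains to show that $I\ge cK_0$.

Call $T$ *admissible* if $d(S)\ge0$ for all $S\subseteq T$, and *critical* if in addition $d(T)=0$. The empty graph is critical. For all $S$ and $T$,

$$d(S\cup T)+d(S\cap T)=d(S)+d(T)-\{|V(S)\cap V(T)|-v(S\cap T)\}.\tag{8}$$

So if $S$ and $T$ are critical and $S\cup T$ is admissible, then $S\cup T$ and $S\cap T$ are critical and $V(S)\cap V(T)=V(S\cap T)$.

For a nonempty critical graph $H$, let $H^-$ be the union of its proper critical subgraphs. Call $H$ an *atom* if $H^-\ne H$. In that case $H^-$ is its *base*, $Q(H)=H\setminus H^-$ is its *top*, and the $\alpha|Q(H)|$ vertices in $V(H)\setminus V(H^-)$ are its *new vertices*. In particular, $|Q(H)|$ is a positive multiple of $b$. We will use three facts.

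* **(F1)** Every critical graph is the union of its atoms. This follows by induction on the number of edges.
* **(F2)** If $H$ is an atom and $H^-\subsetneq S\subsetneq H$, then $d(S)\ge1/b$. This is immediate from the definition.
* **(F3)** If $H$ is an atom, $T$ is critical, $H\cup T$ is admissible and $H\not\subseteq T$, then $T$ contains no top edge and no new vertex of $H$. Indeed, $H\cap T$ is a proper critical subgraph of $H$ with vertex set $V(H)\cap V(T)$.

By (5),

$$\sum_{|S|\le2L,\ d(S)\le0}(4p)^{|S|}\ \text{ is moderate},\qquad\sum_{|S|\le2L,\ d(S)<0}(4p)^{|S|}\ \text{ is negligible}.\tag{9}$$

Let $\Omega$ be the event that every subgraph of $G$ with at most $2L$ edges is admissible. By (9), $P(\Omega^c)$ is negligible.

Among graphs with at most $L$ edges, the inadmissible ones have negligible weight, by Lemma 1 and (9). An admissible graph that is not critical has an edge lying in none of its critical subgraphs. Such graphs therefore have negligible weight, by Lemma 2 and (7). Writing $\mathcal C$ for the family of nonempty critical graphs with at most $L$ edges, we conclude that

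$$W(\mathcal C)\ge1/8-o(1).\tag{10}$$

#### Step 4: Automorphisms

For critical graphs $R\subsetneq S$, let $\operatorname{aut}(S/R)$ be the number of automorphisms of $S$ that fix $V(R)$ pointwise.

**Lemma 3.** *If $m=|S\setminus R|$, then $\operatorname{aut}(S/R)\le(Cm^{6/(5b)})^m$. Consequently, for $m\le L$,*

$$\frac{\omega^m}{\operatorname{aut}(S/R)}\ge c\,\omega^{\max\{m/4,\ \min(m,2b)\}}\ge c'\,4^m\lambda.\tag{11}$$

*Proof.* Let $D=15b$. The set $V(S)\setminus V(R)$ has at most $m$ vertices. Its subset $X$ of vertices of degree greater than $D$ has at most $2m/D$. Consider the components $\Gamma$ of the graph induced on $V(S)\setminus(V(R)\cup X)$, and choose a root in each.

There are at most $m^{2m/D}$ choices for the images of the vertices of $X$. Once the images of the roots are also chosen, following spanning trees leaves at most $D^m$ choices for the rest. It remains to count the choices for the roots.

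Let $\Delta(\Gamma)$ be the number of vertices of $\Gamma$ minus $\alpha$ times the number of edges meeting $\Gamma$. Deleting $\Gamma$ from $S$ leaves a graph with $0\le d\le-\Delta(\Gamma)$, so $\Delta(\Gamma)\le0$. Every component is of one of three kinds.

* Components with more than $D$ vertices. There are at most $m/D$ of them, with at most $m$ choices for each root.
* Components with $\Delta(\Gamma)=0$. Each meets at least $b$ edges, and no edge meets two components. So there are at most $m/b$ of them, with at most $m$ choices for each root.
* Components with at most $D$ vertices and $\Delta(\Gamma)\le-1/b$. Each has at most $D^2$ outside neighbors, all in $X\cup V(R)$. If $t$ such components have the same neighbor set, the edges meeting them form a graph with $0\le d\le D^2-t/b$, so $t\le bD^2$. The image of the neighbor set is already determined, so each root has at most $bD^3$ possible images.

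The total is at most $C^mm^{m/b+3m/D}$, which is the first claim.

If $m\le8b$, the number of automorphisms is bounded. If $8b<m\le L$, then $m^{6/(5b)}\le\omega^{18/25}$, so the left side of (11) is at least $\omega^{m/4}\ge\lambda\omega^{m/8}$. Since $m\ge b$, this proves (11). ∎

#### Step 5: Conditioning on atoms

For a critical graph $T$, let $h(T)$ be the largest number of edges in an atom of $T$. For $1\le h\le L$, let $F_h$ be the conditional expectation of $f$ given the set of atoms of $G$ with at most $h$ edges.

**Lemma 4.** *The sum of $\{\hat f(T)-\hat F_h(T)\}^2$ over $T\in\mathcal C$ with $h(T)\le h$ is negligible.*

*Proof.* The function $r=f-F_h$ is invariant under relabeling, has mean zero and satisfies $|r|\le1$. Put $\rho(U)=(\sigma/p)^{|U|}\hat r(U)$. Invariance and Parseval's identity give $\rho(U)^2\le1/\operatorname{ex}(U)$. Hence $|\rho(U)|\le\Lambda_0^{-1/2}$ if $|U|\le L$ and $d(U)>0$.

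For $T$ as in the statement, (F1) shows that the event $T\subseteq G$ is determined by the conditioning. Therefore

$$0=p^{-|T|}E(r\,1\{T\subseteq G\})=\sum_{U\subseteq T}\rho(U).$$

Each nonempty $U\subsetneq T$ either has $d(U)>0$ or is critical with $h(U)\le h$. Since $(2L+1)^t-(2L)^t\le(2L)^t$ for $t\le L$, induction gives $|\rho(T)|\le(2L)^{|T|}\Lambda_0^{-1/2}$. Finally, $\hat r(T)^2\le(2p)^{|T|}\rho(T)^2$, and we sum using (9). ∎

#### Step 6: An isoperimetric inequality for atoms

Define

$$I_j=E\Big[1_\Omega\sum_{\substack{\text{atoms }H\subseteq G\\|H|=j}}\ \sum_{e\in Q(H)}|f(G)-f(G-e)|\Big].$$

On $\Omega$, fact (F3) shows that an edge lies in the top of at most one atom with at most $L$ edges. Hence $\sum_{j\le L}I_j\le I$.

**Lemma 5.** *For $1\le h\le L$ and $\lambda^{-2}\le\theta\le1/2$, up to a negligible additive error,*

$$\sum_T\{1-(1-\theta)^{|T|}\}\hat F_h(T)^2\le\frac C{\sqrt\lambda}\sum_{j\le h}\{\sqrt\theta+\min(1,j\theta)\}\,I_j.$$

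*Proof.* Color the edges of $G$ independently, red with probability $\theta$ and blue otherwise, and call the result $\tilde G$. Containment and isomorphism of colored graphs are required to respect colors.

*A martingale.* List the isomorphism types $\tau_1,\dots,\tau_\ell$ of colored atoms that have at most $h$ edges and at least one red edge, in nondecreasing order of size. The number $\ell$ is moderate. Let $Z_0$ be the set of all-blue atoms of $\tilde G$ with at most $h$ edges. Obtain $Z_i$ from $Z_{i-1}$ by adding the atoms of $\tilde G$ of type $\tau_i$, and put $M_i=E(f\mid Z_i)$.

Given the uncolored atoms, their colors are independent of $G$. Hence $M_\ell=F_h$. Also, $Z_0$ is a function of the blue graph. The conditional expectations of the $\chi_T$ given the blue graph are orthogonal, with squared norms at most $(1-\theta)^{|T|}$. So the left side of the lemma is at most

$$\|M_\ell\|_2^2-\|M_0\|_2^2=\|M_\ell-M_0\|_2^2\le\sum_{i=1}^\ell E|M_i-M_{i-1}|.\tag{12}$$

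*Reduction to counts.* Fix $i$, and let $m$ be the size of the top of $\tau_i$. Call two colored copies of $\tau_i$ in $K_n$ equivalent if they have the same colored base and are isomorphic by a map that fixes the vertices of this base. Call the equivalence classes *slots*. For a slot $s$, let $R_s$ be its base and $N_s$ the number of its members contained in $\tilde G$. Write $N=(N_s)$. The slot is *active* if $R_s\subseteq\tilde G$. By (F1), $Z_{i-1}$ determines which slots are active.

The expected number $\nu$ of members of a slot whose top is contained in $\tilde G$ does not depend on the slot. If $\pi$ denotes the probability of the color pattern on the top, then (11) gives

$$\nu\ge c\,4^m\lambda\,\pi.\tag{13}$$

In particular, $1/\nu$ is moderate.

Suppose that $\Omega$ holds and that $H\subseteq\tilde G$ has type $\tau_i$. No other member of $Z_i$ contains $H$, since each is either all blue or no larger than $H$. By (F3), no other member of $Z_i$ contains a top edge or a new vertex of $H$. This has two consequences.

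(a) Deleting a top edge of $H$ removes $H$ from $Z_i$ and leaves the rest of $Z_i$ unchanged.

(b) If two colored graphs in $\Omega$ have the same $Z_{i-1}$ and the same $N$, then a vertex permutation carries one set $Z_i$ to the other. To construct it, fix the vertices used by $Z_{i-1}$ and match the new vertices slot by slot. By invariance, $M_i$ takes the same value on the two graphs.

By (b), the sign of $M_i-M_{i-1}$ agrees on $\Omega$ with a function $\varphi(Z_{i-1},N)\in[-1,1]$. With $g=f-M_{i-1}$, we obtain

$$E|M_i-M_{i-1}|\le E\{g\,\varphi(Z_{i-1},N)\}+2P(\Omega^c).\tag{14}$$

*The Stein–Chen equation.* For any $\psi:\mathbb N_0\to[-1,1]$ there is a function $u$ with $|u|\le2\nu^{-1/2}$ and

$$\psi(k)-E\psi\{\mathrm{Po}(\nu)\}=ku(k)-\nu u(k+1).$$

This follows by linearity from the case of indicator functions (Barbour, Holst and Janson, 1992, Lemma 1.1.1). Fix a value $z$ of $Z_{i-1}$. Average $\varphi(z,\cdot)$ over the active coordinates one at a time against $\mathrm{Po}(\nu)$, and apply the equation to each successive difference. This gives the identity

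$$\varphi(z,N)=\varphi_0(z)+\sum_s\{N_su_s(z,N)-\nu u_s(z,N+1_s)\},\tag{15}$$

where $1_s$ is a unit vector, $|u_s|\le2\nu^{-1/2}$, and $u_s=0$ for inactive slots. No assumption on the law of $N$ has been made. The term $\varphi_0$ contributes nothing to (14), because $E(g\mid Z_{i-1})=0$.

Put $\Psi_s(\tilde G)=g\,u_s(Z_{i-1},N+1_s)$. If $\Omega$ holds, $H\in s$ is contained in $\tilde G$, and $e\in Q(H)$, then (a) gives

$$g\,u_s(Z_{i-1},N)=\Psi_s(\tilde G-e)+\{f(G)-f(G-e)\}\,u_s(Z_{i-1},N).\tag{16}$$

Let $p_e$ be $p\theta$ or $p(1-\theta)$, according to the color of $e$ in $H$. By independence of the edges,

$$\frac1m\sum_{H\in s}\sum_{e\in Q(H)}E\big[1\{H\subseteq\tilde G\}\Psi_s(\tilde G-e)\big]=E(\Psi_sX_s),$$

where

$$X_s=\frac1m\sum_{H\in s}\sum_{e\in Q(H)}\frac{p_e}{1-p}\,1\{Q(H)-e\subseteq\tilde G,\ e\notin G\}.$$

The variable $X_s$ is independent of the event that $s$ is active. Average (16) over $e$, sum over $H$ and $s$, and use (15). The result is

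$$
\begin{aligned}
E(g\varphi)\le{}&\frac2{\sqrt\nu}\,E\Big[1_\Omega\sum_{\substack{H\subseteq\tilde G\\H\text{ of type }\tau_i}}\sum_{e\in Q(H)}|f(G)-f(G-e)|\Big]\\
&+\frac4{\sqrt\nu}\,E\Big(1_{\Omega^c}\sum_sN_s\Big)+\frac2{\sqrt\nu}\sum_s\nu P(R_s\subseteq\tilde G)\,E\Big|\frac{X_s}\nu-1\Big|.
\end{aligned}\tag{17}
$$

*The error terms.* By (8), a union of two critical graphs has $d\le0$. So (9) shows that $\sum_sN_s$ has a moderate second moment. By the Cauchy–Schwarz inequality, the second term of (17) is negligible. Moreover, $\sum_s\nu P(R_s\subseteq\tilde G)=E\sum_sN_s$ is moderate. For the third term it therefore suffices to show that $E|X_s/\nu-1|$ is negligible.

Replacing each factor $1\{e\notin G\}/(1-p)$ by 1 changes $X_s/\nu$ by at most $2p$ in $L^1$. Fix $H\in s$. After this replacement, $X_s/\nu$ is the average over $e\in Q(H)$ of

$$Y_e=E_\iota\,\frac{1\{\iota(Q(H)-e)\subseteq\tilde G\}}{P\{\iota(Q(H)-e)\subseteq\tilde G\}}.$$

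Here $\iota$ fixes $V(R_s)$ and maps the new vertices by a uniform injection into the remaining vertices. We have $EY_e=1$.

Two independent injections have exactly $k$ common new vertices with probability at most $(2L^2/n)^k$. If the two images of $Q(H)-e$ then share $t\ge1$ edges, (F2) gives $\alpha t\le k-1/b$. The expected product of the two normalized indicators is in that case at most $(p\theta)^{-t}\le\theta^{-L}n^{k-1/b}$. If the images share no edge, it equals 1. Therefore

$$\operatorname{var}Y_e\le n^{-1/b}\,\theta^{-L}\sum_{k\le L}(2L^2)^k,$$

which is negligible.

*Summing over types.* Sum the first term of (17) over $i$, use (13), and average over the colors given $G$. Consider an uncolored atom $H\subseteq G$ with $j$ edges, $m$ of them in its top. A top pattern containing red has $\pi\le\theta$, and the base contains red with probability at most $\min(1,j\theta)$. There are $2^m$ top patterns, so

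$$E\big[1\{H\text{ has a red edge}\}\,\pi^{-1/2}\big]\le2^m\{\sqrt\theta+\min(1,j\theta)\}.$$

The factor $2^m$ cancels against (13). Together with (12) and (14), this proves the lemma. ∎

#### Step 7: Conclusion

Lemmas 4 and 5, with $h=L$ and $\theta=1/2$, give $W(\mathcal C)\le CI/\sqrt\lambda+o(1)$. By (10), $I\ge c\sqrt\lambda$. This completes the case $b\le\binom a2$.

Suppose now that $b>\binom a2$. A critical graph with $b$ edges would have $a$ vertices, which is impossible. So every nonempty critical graph has at least $2b$ edges. Call $T\in\mathcal C$ *short* if $|T|\le h(T)(\log\omega)/500$, and *long* otherwise.

Let $T$ be short with $h(T)=j$. Choose $e_T$ in the top of an atom $H\subseteq T$ with $j$ edges, and let $e_T\in S\subseteq T$. If $S$ is critical, it contains $H$ by (F3). Then (11), with $R=\emptyset$, gives

$$\operatorname{ex}(S)\ge\Lambda:=c\,\omega^{\max(2b,\,j/4)}.$$

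If $S$ is not critical, the same bound follows from (7), because $\Lambda$ is moderate. Now

$$I^{3/4}\le\omega^{9b/20},\qquad\Lambda^{1/4}\ge c\,\omega^{9b/20+j/160}.$$

By Lemma 2, the short graphs with $h(T)=j$ have weight at most

$$C\omega^{j(\log4)/500-j/160}\le C\omega^{-j/300}.$$

Summing over $j\ge1$ shows that the short graphs have total weight $o(1)$.

For each power of two $t<2L$, let $\mathcal C_t$ consist of the long graphs with $t/2<h(T)\le t$. Apply Lemmas 4 and 5 with $h=\min(t,L)$ and $\theta=1/(t\log\omega)$. Every $T\in\mathcal C_t$ has $\theta|T|\ge1/1000$. So, up to a negligible error,

$$W(\mathcal C_t)\le\frac C{\sqrt\lambda}\sum_{j\le\min(t,L)}\Big(\frac1{\sqrt{t\log\omega}}+\frac j{t\log\omega}\Big)I_j.$$

For fixed $j$, both terms form geometric series over the powers of two $t\ge j$. Hence

$$W(\mathcal C)\le\frac{CI}{\sqrt{\lambda\log\omega}}+o(1),$$

and (10) gives $I\ge c\sqrt{\lambda\log\omega}$. ∎

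### B.3. Proof of Theorem 3

Consider any edge probability of order $p$, so that $\omega=(\log n)^{O(1)}$. Let $L=\lfloor\delta K\rfloor$. Every nonempty $S$ with $|S|\le L$ has $|d(S)|\ge c_\alpha/L$, and

$$B:=n^{c_\alpha/L}\ge(\log n)^{c_\alpha L/\delta^2}.$$

Suppose that $I\le L/16$. By Lemma 1 and (5), the inadmissible graphs with at most $L$ edges have weight at most $B^{-1}(\log n)^{O(L)}$. By Lemma 2 and (4), the nonempty admissible ones have weight at most $B^{-1/4}(\log n)^{O(L)}$. For small $\delta$ both bounds tend to zero, so $\operatorname{var}f\le1/16+o(1)$. Thus $I>L/16$ whenever $\operatorname{var}f\ge3/16$, and (i) follows as in Section B.1.

For (ii), write $p=n^{-\alpha'}$. Put $\eta=(1-\alpha)/8$ and $\alpha''=\alpha'-\eta/K^2$. For a constant $D\ge1$, Dirichlet's theorem gives integers $v$ and $1\le m\le DK$ with $|m\alpha''-v|\le1/(DK)$. Then

$$\frac{c_\alpha}m\le|m\alpha-v|\le\frac1{DK}+\frac{(|\beta|+\eta)m}{K^2}.$$

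So $m\ge cK$, with $c$ independent of $D$. For large $D$, the ratio $\xi=v/m$ therefore satisfies $|\alpha''-\xi|\le\eta/K^2$. Since $n^{1/K^2}=\log n$,

$$1\ge pn^\xi\ge(\log n)^{-2\eta}\ge m^{\xi-1}.$$

Thus (2) holds with $m\asymp K$, and Example 1 applies. ∎

### B.4. Derivations for Example 1

We first show that, for a large constant $C_1$ and $q=C_1n^{-\xi}m^{\xi-1}$, the graph $G(n,q)$ contains a subgraph with $v$ vertices and $m$ edges with probability at least $1/2$. We apply the second moment method to a distribution that is spread in the sense of Frankston et al. (2021). Its members are cycles with evenly distributed chords, in the spirit of Ruciński and Vince (1986).

Start with the cycle on $\mathbb Z_v$, and put

$$m_i=\lfloor i(m-v)/v\rfloor-\lfloor(i-1)(m-v)/v\rfloor.$$

Independently for each $i$, join $i$ to a uniform set of $m_i$ vertices among $i+2,\dots,i+\lfloor(v-1)/2\rfloor$. The result is a simple graph with $m$ edges. Embed it in $K_n$ by a uniform injection, and call the image $H$.

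A proper subset $U\subset\mathbb Z_v$ consisting of $r$ arcs spans $|U|-r$ cycle edges and at most $|U|(m-v)/v+r$ chords. So every subgraph of $H$ with $k$ vertices and $s$ edges has $k\ge\xi s$. Moreover, any fixed graph $S$ with $k$ vertices and $s$ edges satisfies

$$P(S\subseteq H)\le C^sv^{k-s}n^{-k}.\tag{18}$$

To see this, choose the set $S_1\subseteq S$ of edges that come from the cycle, in at most $2^s$ ways. At most $2^kv^{k-|S_1|}$ injections $V(S)\to\mathbb Z_v$ send $S_1$ into the cycle. Each agrees with the embedding with probability at most $2n^{-k}$. The remaining edges are chords with probability at most $(C/v)^{s-|S_1|}$. Since $k\le2s$, this gives (18).

Let $X=q^{-m}P(H\subseteq G\mid G)$ with $G\sim G(n,q)$, so that $EX=1$. There are at most $(3n/k)^k(6s)^s$ graphs with $k$ vertices and $s$ edges. For an independent copy $H'$ of $H$, it follows that

$$
\begin{aligned}
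EX^2=Eq^{-|H\cap H'|}&\le\sum_SP(S\subseteq H)^2q^{-|S|}\\
&\le1+\sum_{s=1}^m\sum_{k\ge\xi s}C^s\Big(\frac{v^2}{ns}\Big)^k\Big(\frac s{v^2q}\Big)^s
\le1+\sum_{s\ge1}\Big(\frac C{m^{1-\xi}n^\xi q}\Big)^s.
\end{aligned}
$$

This is at most 2 for large $C_1$, and then $P(X>0)\ge1/2$.

*Choosing the list.* Assume (2). Put $p'=\max(p,q)$ and $p''=\min(p',n^{-\xi})/2$, both of which have order $p$. Enumerate the isomorphism types with $v$ vertices and $m$ edges, and let $A_k$ be the property of containing one of the first $k$. Take the least $k$ with $\mu_{p'}(A_k)\ge1/2$.

The union of two independent copies of $G(n,p'')$ is stochastically dominated by $G(n,p')$. Hence $\mu_{p''}(A_{k-1})\le1-2^{-1/2}$. The $k$th graph appears in $G(n,p'')$ with probability at most $n^v(p'')^m\le2^{-m}$. So $\mu_{p''}(A_k)<1/2$, and $p_{1/2}\asymp p$. At most $m$ edges of any graph have the property that their deletion destroys $A_k$. By (1), $w(A_k)\ge1/(2m)$.

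*The case $\omega\to0$ and $K_0\le K_\infty$.* Here $\alpha<1$. Take $v=a\lceil K_0\rceil$ and $m=b\lceil K_0\rceil$. Then $n^{-\xi}m^{\xi-1}\asymp p$, so (2) holds.

*The case $K_\infty<K_0$, unless $\alpha=1$ and $\omega\to0$.* Since $K_\infty\ge c\sqrt{\log n}$, we have $|\log\omega|\ge c\log\log n$. Let $\epsilon$ be the sign of $\log\omega$. Choose $m$ within $b$ of $(\log n)/(b|\log\omega|)$ with $am\equiv\epsilon\pmod b$, and set $v=(am-\epsilon)/b$. Then $m\asymp K_\infty$, $v\le m$, and

$$|\log(pn^\xi)|=\Big||\log\omega|-\frac{\log n}{bm}\Big|=O\Big(\frac{\log^2\omega}{\log n}\Big)=O(1).$$

So (2) holds.

*The case $\alpha=1$ and $\omega\to0$.* Let $k$ be the least positive integer with $kn^{-1/k}\ge\omega$. Taking logarithms shows that $k\asymp K_\infty$. In particular $(\log n)/k^2=O(1)$, so minimality gives $kn^{-1/k}\asymp\omega$.

Let $A$ be the property of containing a star with $k$ edges, and put $q=xkn^{-1-1/k}$. For $x=1/6$, a union bound gives $\mu_q(A)\le n(3nq/k)^k=2^{-k}$. For $x=4$, split the vertices into two halves. Each vertex of the smaller half independently has at least $k$ neighbors in the other with probability at least

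$$\{nq/(2k)\}^k(1-q)^n\ge2^{k-1}/n.$$

Hence $\mu_q(A)\to1$. It follows that $p_{1/2}\asymp p$, and $w(A)\ge1/(2k)$ as before. ∎

### B.5. Derivations for Example 2

Here and in Section B.6, the condition $K_0\le K_\infty$ implies that $\omega=(\log n)^{O(1)}$. We use two published results.

First, whenever $v-1\le m\le\binom v2$, there is a graph with $v$ vertices and $m$ edges in which any $v'\ge2$ vertices span at most $m(v'-1)/(v-1)$ edges (Ruciński and Vince, 1986). If $v=\alpha m$, every nonempty proper subgraph of it has $d>0$.

Second, the total variation distance between $\sum_i1\{Q_i\subseteq G(n,q)\}$ and a Poisson variable with the same mean is at most

$$\sum_{i,j:\,Q_i\cap Q_j\ne\emptyset}q^{|Q_i|+|Q_j|}+\sum_{i\ne j:\,Q_i\cap Q_j\ne\emptyset}q^{|Q_i\cup Q_j|}\tag{19}$$

(Arratia, Goldstein and Gordon, 1989).

Take the graph from the first result with $v=a$ and $m=b$. Let $X$ count its copies in $G(n,q)$, and let $\nu(q)=EX$. Then $\nu(q)=\nu(p)(q/p)^b$ and $\nu(p)\asymp\lambda=\omega^b$. The union of two distinct copies that share an edge has $d\le-1/b$. So (19) is at most $n^{-c}$, uniformly for $q\in[p/2,2p]$.

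Let $A=\{X\ge\nu(p)\}$. At $q=p\exp[x/\{b\sqrt{\nu(p)}\}]$, the normal approximation to the Poisson law gives $\mu_q(A)\to\Phi(x)$, where $\Phi$ is the standard normal distribution function. Hence $p_{1/2}\asymp p$ and $w(A)\asymp\lambda^{-1/2}$. ∎

### B.6. Derivations for Example 3

By the first result quoted in Section B.5, there is a fixed critical graph $R$ with at least $b$ vertices, all of whose nonempty proper subgraphs have $d>0$. Add a path on new vertices $x_1,\dots,x_a$. Join each $x_i$ to

$$\lfloor i(b-a)/a\rfloor-\lfloor(i-1)(b-a)/a\rfloor$$

vertices of $R$, and join $x_1$ to one more. Let $Q$ be the set of $b$ added edges, and put $H=R\cup Q$.

Counting over the intervals of the path shows that, if $s$ edges of $Q$ touch $k$ new vertices, then $\alpha s\le k$. For $0<s<b$ the number $\alpha s$ is not an integer, so $\alpha s\le k-1/b$. It follows that $H$ is critical and that its only critical subgraphs are $\emptyset$, $R$ and $H$.

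For a copy $R'$ of $R$ in $K_n$, let $N(R')$ count the copies of $H$ with base $R'$ whose top lies in $G(n,q)$. This variable is independent of the edges of $R'$. Its mean is $\nu(q)=\nu(p)(q/p)^b$, with $\nu(p)\asymp\lambda$. By (19) and the bound $\alpha s\le k-1/b$, its law is within $n^{-c}$ of $\mathrm{Po}\{\nu(q)\}$ for $q\in[p/2,p]$.

Let $Y$ count the copies $R'\subseteq G$ with $N(R')\ge t$, and let $A=\{Y\ge1\}$. Write $M(q)\asymp\omega^{|R|}$ for the expected number of copies of $R$. Then

$$EY=y(q)+o(1),\qquad y(q):=M(q)\,P[\mathrm{Po}\{\nu(q)\}\ge t].$$

Let $\Omega'$ be the event that every subgraph of $G$ with at most $2|H|$ edges is admissible. It fails with probability at most $n^{-c}$. On $\Omega'$, identity (8) shows that copies of $H$ with different bases are edge-disjoint.

The inequality of van den Berg and Kesten (1985) bounds the probability that two increasing events occur on disjoint edge sets by the product of their probabilities. For $t\ge1$ it gives $E\{Y(Y-1)1_{\Omega'}\}\le(EY)^2$. The number of copies of $R$ has second moment $\omega^{O(1)}$, so $E(Y1_{\Omega'})=EY-o(1)$. The first and second moment methods now show that, for $0.4\le y(q)\le2$,

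$$\frac{y(q)}{1+y(q)}-o(1)\le\mu_q(A)\le y(q)+o(1).\tag{20}$$

Take the largest integer $t$ with $y(p)\ge2$. Since $M(p)\to\infty$, we have $t\ge\nu(p)$, and hence $y(p/2)\le M(p)\exp(-c\lambda)\to0$. So there are $p/2<q_1<q_2<q_3\le p$ at which $y$ equals $0.4$, $0.7$ and $2$. By (20),

$$p_{1/2}\in[q_1,q_3],\qquad[q_1,q_2]\subseteq[p_{1/4},p_{3/4}].$$

It remains to bound $q_2/q_1$ from below. With $\Pi\sim\mathrm{Po}(\nu)$ and $\nu=\nu(q)$,

$$\frac{d\log y}{d\log q}=|R|+b\,E(\Pi-\nu\mid\Pi\ge t).$$

On $[q_1,q_2]$ we have $P(\Pi\ge t)\ge0.4/M(q)$. For $0<z\le1$, Jensen's inequality gives

$$z\,E(\Pi-\nu\mid\Pi\ge t)\le\log\frac{E\exp\{z(\Pi-\nu)\}}{P(\Pi\ge t)}\le\nu z^2+C\log\omega.$$

Taking $z=\sqrt{(\log\omega)/\lambda}$ bounds the logarithmic derivative of $y$ by $C\sqrt{\lambda\log\omega}$. Therefore

$$w(A)\ge\log(q_2/q_1)\ge c\,(\omega^b\log\omega)^{-1/2}.\qquad∎$$
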